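\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,times}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}

\title{Three-dimensional stability of the stationary flow\\ around a fast rotating cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}
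\maketitle

\noindent{\bf Abstract.}\, An infinite cylinder rotating in a viscous fluid drives the scale-critical stationary flow $\alpha r^{-1}{\bf e}_\theta$. We prove that this flow is asymptotically stable under small three-dimensional perturbations at every sufficiently large Reynolds number $|\alpha|$. The boundary condition is no-slip, the perturbations have no symmetry, and the cylinder may be replaced by a nearby rough obstacle. The result follows from $L^p$-$L^q$ estimates for the linearized semigroup. The proof also covers small $|\alpha|$. For the remaining bounded range of $\alpha$, it reduces stability to the absence of zeros of finitely many explicit functions.

\section{Introduction}

Let $(r,\theta,z)$ be the cylindrical coordinates in $\R^3$, and let $\Omega$ be a domain surrounding an infinitely long obstacle placed along the $z$-axis. Our subject is the large-time behavior of the linear system
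\begin{equation}\tag{PS}\label{PS}
\left\{
\begin{aligned}
\partial_t v-\Delta v+V\cdot\nabla v+v\cdot\nabla V+\nabla\pi&=0, && t>0,\ x\in\Omega,\\
\dv v&=0, && t\ge0,\ x\in\Omega,\\
v|_{\partial\Omega}=0,\qquad v|_{t=0}&=v_0.
\end{aligned}\right.
\end{equation}
It governs, to first order, a perturbation $v$ of a stationary Navier-Stokes flow $V$; the function $\pi$ is the pressure. The basic example is
\[
\Omega=D:=\{r>1\},\qquad V=\alpha U,\qquad U=\frac{{\bf e}_\theta}{r}.
\]
This is the flow outside a unit cylinder rotating with angular velocity $\alpha$. Since the viscosity is $1$, the number $|\alpha|$ is the Reynolds number.

Outside a bounded obstacle in $\R^3$, small stationary flows of order $|x|^{-1}$ are stable; see Borchers and Miyakawa \cite{BM}. That theory uses the Hardy inequality. Its analogue $\|v/r\|_{L^2}\le C\|\nabla v\|_{L^2}$ is false outside a disk or a cylinder, so even a small multiple of $U$ is not a small perturbation in \eqref{PS}. In the plane, substitutes for the inequality exist for symmetric flows (Yamazaki \cite{Ya}) and for the radial flux carrier (Guillod \cite{Gu}). Maekawa \cite{Ma} proved the stability of $\alpha U$ outside the disk for small $|\alpha|$ by solving the resolvent problem explicitly. Higaki extended this to domains close to the exterior disk \cite{H1}, to three-dimensional perturbations outside the cylinder \cite{H2}, and to flows with suction \cite{H3}. All of these results require a small stationary flow. For fast rotation, planar perturbations of Taylor-Couette flows have been studied by An, He, and Li \cite{AHL} and by Li, Zhang, and Zhang \cite{LZZ}.

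For large $|\alpha|$, three dimensions bring a further difficulty. The angular momentum of $\alpha U$ is constant, so the flow lies exactly on the threshold of Rayleigh's criterion for centrifugal instability. Axisymmetric modes are covered by the argument of Synge \cite{Sy}, but there is no Squire theorem reducing the other modes to planar ones. Indeed, the computations of Deguchi \cite{De} show that a Taylor-Couette flow satisfying Rayleigh's criterion can have unstable non-axisymmetric modes. The purpose of this paper is to prove that $\alpha U$ is nevertheless stable for all large $|\alpha|$. As in \cite{H1}, we allow the domain and the flow to lose their symmetry. Fix $\gamma>0$.

\begin{assumption}\label{ass}
Let $\alpha\in\R\setminus\{0\}$ and $d\in(0,\frac14)$.

\noindent{\rm (1)} The domain $\Omega\subset\R^3$ satisfies $D\subset\Omega\subset\{r>1-d\}$.

\noindent{\rm (2)} The field $V$ is divergence-free, and $V=\alpha U+R$ with $|R|\le d\,r^{-1-\gamma}$ in $\Omega$.
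\end{assumption}

\begin{remark}
The boundary of $\Omega$ need not be regular, and both $\Omega$ and $R$ may depend on $\theta$ and $z$. The case $\Omega=D$, $R=0$ is admissible for every $d$.
\end{remark}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the inner product of $L^2$. Let $\cV=\cV(\Omega)$ be the space of divergence-free fields in $W^{1,2}_0(\Omega)^3$, and let $L^2_\sigma(\Omega)$ be its closure in $L^2(\Omega)^3$. Since $V$ is bounded, the form
\[
\mathfrak a(v,w)=\langle\nabla v,\nabla w\rangle-\langle V\otimes v+v\otimes V,\nabla w\rangle,\qquad v,w\in\cV,
\]
is closed and sectorial. We denote the associated operator in $L^2_\sigma(\Omega)$ by $\A_V$. The solution of \eqref{PS} is given by the analytic semigroup $e^{-t\A_V}$, which also acts on the antidual space $\cV^*$. For $\frac65\le q\le2$ we regard $f\in L^q(\Omega)^3$ as the element $\langle f,\cdot\rangle$ of $\cV^*$; this takes the place of the Helmholtz projection.

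\begin{theorem}\label{thm1}
There are absolute constants $\alpha^*,\alpha_*>0$ with the following property. If
\[
|\alpha|\ge\alpha^*\qquad\text{or}\qquad 0<|\alpha|\le\alpha_*,
\]
then there are $d_*,C>0$, depending only on $\alpha$ and $\gamma$, such that under Assumption \ref{ass} with $d\le d_*$ we have
\begin{align}
\|e^{-t\A_V}f\|_{L^p(\Omega)}&\le C\,t^{-\frac32(\frac1q-\frac1p)}\|f\|_{L^q(\Omega)},\label{lplq}\\
\|\nabla e^{-t\A_V}f\|_{L^2(\Omega)}&\le C\,t^{-\frac12-\frac32(\frac1q-\frac12)}\|f\|_{L^q(\Omega)}\label{grad}
\end{align}
for all $t>0$, $\frac65\le q\le2\le p\le6$, and $f\in L^q(\Omega)^3$.
\end{theorem}

When $V$ is a stationary Navier-Stokes flow, a perturbation of $V$ obeys
\begin{equation}\tag{INS}\label{INS}
v(t)=e^{-t\A_V}v_0-\int_0^te^{-(t-s)\A_V}(v\cdot\nabla v)(s)\dd s.
\end{equation}

\begin{theorem}\label{thm2}
Let $\alpha$, $\Omega$, and $V$ be as in Theorem \ref{thm1}. There are $\varepsilon,C>0$, depending only on $\alpha$ and $\gamma$, such that for every $v_0\in\cV$ with $\|v_0\|_{W^{1,2}}\le\varepsilon$ the equation \eqref{INS} has a unique solution $v\in C([0,\infty);L^2_\sigma(\Omega))\cap C((0,\infty);\cV)$ with
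\[
\|v\|_{\mathcal X}:=\sup_{t>0}\big(\|v(t)\|+(1+t)^{\frac12}\|\nabla v(t)\|\big)<\infty.
\]
It satisfies $\|v\|_{\mathcal X}\le C\|v_0\|_{W^{1,2}}$ and $\|v(t)\|+t^{\frac12}\|\nabla v(t)\|\to0$ as $t\to\infty$.
\end{theorem}

\begin{remark}
(1) The main new case is $|\alpha|\ge\alpha^*$. For small $|\alpha|$, the stability of $\alpha U$ in $D$ is due to \cite{H2}. We include a short proof for small $|\alpha|$ because it extends that result to the setting of Assumption \ref{ass}.

(2) We do not settle the range $\alpha_*<|\alpha|<\alpha^*$. We do prove both theorems for every $\alpha\ne0$ for which the functions $E_n$ defined in \eqref{E} have no zeros, and we show that only the modes with $|n|\,|n+i\alpha|<\alpha^*$ need to be checked. Zeros have recently been excluded at all Reynolds numbers for plane Couette and pipe flows \cite{CP}; we do not use that work. The dependence of our constants on $\alpha$ is not tracked.
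\end{remark}

Both theorems rest on a resolvent estimate which is uniform in the half-plane $\Rea\lambda\ge0$. Let us describe its proof, writing $n$ and $k$ for the wave numbers in $\theta$ and $z$. The energy method handles large $|\lambda|$, large $|n|$, large $|k|$, and $n=0$. For the other modes we add to $v$ a gradient which removes the pressure. This is the impulse formulation of Kuz'min \cite{Ku} and Oseledets \cite{Os}. Because $U$ is irrotational, the resulting system splits into three scalar Bessel equations of orders $\mu+1$, $\mu-1$, and $\mu$, where $\mu^2=n^2+in\alpha$. All three orders have positive real part when $n\alpha\ne0$. Thus the impulse satisfies the Hardy-type bound which the velocity does not.

The no-slip condition then becomes a $2\times2$ linear system with determinant $E_n(\lambda,k)$. This determinant is continuous and nonzero at $(\lambda,k)=(0,0)$ for every $\alpha\ne0$, so very long waves are harmless at any Reynolds number. To exclude the other zeros when $|\mu|$ is large, we rescale at the wall. A decay estimate which is uniform across the critical layer allows us to pass to the limit in all regimes of $(n,k,\lambda)$ at once. The limit is the problem for plane Couette flow in a half-space, where the work of Wasow \cite{Wa} and Romanov \cite{Ro} applies.

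Section \ref{sec.pre} contains the impulse formulation and the energy estimates. The low modes are analyzed in Section \ref{sec.res}, which ends with the resolvent estimate in $\Omega$. Section \ref{sec.proof} deduces the two theorems. Appendix \ref{app.bessel} concerns Bessel functions, and Appendices \ref{app.large} and \ref{app.small} exclude the zeros of $E_n$.

\section{Preliminaries}\label{sec.pre}

In Sections \ref{sec.pre}--\ref{sec.proof} we assume $\alpha\ne0$, and constants may depend on $\alpha$ and $\gamma$ but not on $d$, $\Omega$, or $R$. Until Section \ref{sec.proof} we always have $\Rea\lambda\ge0$.

\subsection{Vector calculus in cylindrical coordinates and Fourier modes}

We expand the cylindrical components of a field on $D$ in a Fourier series in $\theta$ and a Fourier integral in $z$. A \emph{mode field} with indices $(n,k)\in\Z\times\R$ is a triple $u=(u_r,u_\theta,u_z)$ of functions of $r>1$. It stands for $(u_r{\bf e}_r+u_\theta{\bf e}_\theta+u_z{\bf e}_z)e^{in\theta+ikz}$, and scalar functions are treated likewise. Norms and Sobolev spaces of mode fields refer to the measure $r\dd r$ on $(1,\infty)$. With $m=|n|$ we have
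\begin{gather}
\nabla\chi=\Big(\chi',\frac{in}r\chi,ik\chi\Big),\qquad
\dv u=\frac{(ru_r)'}r+\frac{in}ru_\theta+iku_z,\notag\\
|\nabla u|^2=|u'|^2+k^2|u|^2+\frac{|inu_r-u_\theta|^2+|inu_\theta+u_r|^2+n^2|u_z|^2}{r^2},\label{gradnorm}\\
|\nabla u|^2\ge k^2|u|^2+\frac{(m-1)^2(|u_r|^2+|u_\theta|^2)+m^2|u_z|^2}{r^2}.\label{hardy}
\end{gather}
Put $Bv=U\cdot\nabla v+v\cdot\nabla U$. Then $|Bv|\le r^{-1}|\nabla v|+r^{-2}|v|$, and on mode fields
\begin{equation}\label{B}
Bu=r^{-2}\,(inu_r-2u_\theta,\ inu_\theta,\ inu_z).
\end{equation}

We shall need to lift boundary values. Fix a smooth function $\eta_0$ with $\eta_0=1$ near $r=1$ and $\eta_0=0$ for $r\ge2$. For $n\ne0$ and $b\in\mathbb C^3$ define $\ell=\ell[b]$ by
\begin{equation}\label{lift}
r\ell_r=\big(b_r-(r-1)(inb_\theta+ikb_z)\big)\eta_0,\qquad \ell_z=b_z\eta_0,\qquad
\ell_\theta=-\frac{(r\ell_r)'+ikr\ell_z}{in}.
\end{equation}
Then $\dv\ell=0$, $\ell(1)=b$, and $\|\ell\|_{W^{1,2}}\le C|b|$ for bounded $(n,k)$. For $n=0$ and $b=(0,b_\theta,0)$ we set $\ell[b]=\eta_0b$, which has the same properties.

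\subsection{The impulse formulation}

Let $n\ne0$, and take the square roots
\[
\mu=(n^2+in\alpha)^{\frac12},\qquad\kappa=(\lambda+k^2)^{\frac12}
\]
with nonnegative real parts. Then $\Rea\mu>m\ge1$, $|\arg\kappa|\le\frac\pi4$, and $|\kappa|^2\ge\max\{|\lambda|,k^2\}$. Define
\[
L_\nu=-\partial_r^2-\frac1r\partial_r+\frac{\nu^2}{r^2}+\kappa^2,\qquad \cL=\lambda-\Delta+\alpha B,
\]
and for a mode field $W$ set $W_\pm=\frac{\mu}{in}W_\theta\mp W_r$.

\begin{lemma}\label{lem.diag}
We have $(\cL W)_\pm=L_{\mu\pm1}W_\pm$ and $(\cL W)_z=L_\mu W_z$. Moreover, $\cL\nabla\chi=\nabla L_\mu\chi$ for every scalar $\chi$.
\end{lemma}

\begin{proof}
The formula for the vector Laplacian and \eqref{B} give the $z$-component, and also
\[
(\cL W)_r=L_\mu W_r+\frac{W_r+(2in-2\alpha)W_\theta}{r^2},\qquad
(\cL W)_\theta=L_\mu W_\theta+\frac{W_\theta-2inW_r}{r^2}.
\]
Since $2in-2\alpha=-2\mu^2/(in)$, it follows that $(\cL W)_\pm=L_\mu W_\pm+(1\pm2\mu)r^{-2}W_\pm$. The last assertion follows from $(\nabla\chi)_\pm=(\frac\mu r\mp\partial_r)\chi$ and the identity $L_{\mu\pm1}(\frac\mu r\mp\partial_r)=(\frac\mu r\mp\partial_r)L_\mu$.
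\end{proof}

Consequently, if $\cL u+\nabla\pi=g$ and $L_\mu\chi=\pi$, then the impulse $W=u+\nabla\chi$ solves $\cL W=g$.

\subsection{A priori estimates by the energy method}

Set
\[
\|v\|_\lambda^2=\|\nabla v\|^2+|\lambda|\|v\|^2,\qquad
\cT(v,w)=\lambda\langle v,w\rangle+\langle\nabla v,\nabla w\rangle+\alpha\langle Bv,w\rangle,
\]
with the same notation for mode fields. As $\Rea\lambda\ge0$,
\begin{equation}\label{coer}
\big|\lambda\|v\|^2+\|\nabla v\|^2\big|\ge2^{-\frac12}\|v\|_\lambda^2.
\end{equation}
A field $v\in\cV$, extended by zero, vanishes for $r\le1-d$. Integration along radial lines therefore gives
\begin{equation}\label{poinc}
\|r^{-1-\gamma}v\|+\|Bv\|+d^{-1}\|v\|_{L^2(\Omega\setminus D)}+d^{-\frac12}\|v\|_{L^2(\partial D)}\le C\|\nabla v\|.
\end{equation}
Define $T_\lambda:\cV\to\cV^*$ by $T_\lambda v=\lambda\langle v,\cdot\rangle+\mathfrak a(v,\cdot)$, and let $\|\cdot\|_{\lambda,*}$ be the norm dual to $\|\cdot\|_\lambda$. By \eqref{poinc} and Assumption \ref{ass},
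\begin{equation}\label{rem}
|(T_\lambda v)(w)-\cT(v,w)|\le Cd\|\nabla v\|\|\nabla w\|.
\end{equation}

\begin{lemma}\label{lem.energy}
{\rm (1)} There are $\lambda_0,d_0>0$ such that, for $|\lambda|\ge\lambda_0$ and $d\le d_0$, the map $T_\lambda$ is an isomorphism and $\|v\|_\lambda\le2\|T_\lambda v\|_{\lambda,*}$.

\noindent{\rm (2)} Let $M=2+8|\alpha|$. If $u$ is a mode field with $|n|>M$ or $|k|>M$, then $|\alpha\langle Bu,u\rangle|\le\frac14\|\nabla u\|^2$.
\end{lemma}

\begin{proof}
(1) By \eqref{poinc} we have $|\langle Bv,v\rangle|\le C|\lambda|^{-\frac12}\|v\|_\lambda^2$. Thus \eqref{coer} and \eqref{rem} give $|(T_\lambda v)(v)|\ge\frac12\|v\|_\lambda^2$, and the Lax-Milgram theorem applies.

(2) By \eqref{hardy} we have $\|u/r\|\le(M-1)^{-1}\|\nabla u\|$. Insert this into
\begin{equation}\label{Bu}
|\langle Bu,u\rangle|\le\|\nabla u\|\|u/r\|+\|u/r\|^2.\qedhere
\end{equation}
\end{proof}

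\section{Resolvent analysis of the low modes}\label{sec.res}

\subsection{The boundary determinant}

Let $n\ne0$. The decaying harmonic function with indices $(n,k)$ is
\[
\phi(r)=\frac{K_m(|k|r)}{K_m(|k|)}\quad(k\ne0),\qquad\phi(r)=r^{-m}\quad(k=0),
\]
where $K_\nu$ is the modified Bessel function of the second kind. The decaying solutions of $L_{\mu\pm1}h=0$ are the multiples of
\[
h_\pm(r)=\frac{2(\kappa/2)^{\mu\pm1}}{\Gamma(\mu\pm1)}K_{\mu\pm1}(\kappa r),
\]
which we extend to $\kappa=0$ by its limit $r^{-(\mu\pm1)}$. Define
\begin{equation}\label{E}
J_\pm=\int_1^\infty(n^2\phi\mp\mu r\phi')h_\pm\dd r,\qquad
E_n(\lambda,k)=h_-(1)J_+-h_+(1)J_-.
\end{equation}
If $W^c$ is the mode field with $W^c_\pm=c_\pm h_\pm$ and $W^c_z=0$, then
\begin{equation}\label{system}
\frac{2\mu}{in}W^c_\theta(1)=c_+h_+(1)+c_-h_-(1),\qquad
2\mu\langle W^c,\nabla\phi\rangle=c_+J_++c_-J_-.
\end{equation}
The determinant of this linear map of $(c_+,c_-)$ is $-E_n$.

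Fix $n$ and $\alpha$. By \eqref{Kbound}, for bounded $(\lambda,k)$ we have
\begin{equation}\label{hphi}
|h_\pm|+|rh_\pm'|\le Cr^{-\Rea(\mu\pm1)}e^{-|\kappa|r/2},\qquad|\nabla\phi|\le Cr^{-m-1}.
\end{equation}
Since $m+\Rea\mu>2$, dominated convergence shows that $h_\pm(1)$, $J_\pm$, and $E_n$ are continuous on $\{\Rea\lambda\ge0\}\times\R$, including the point $(0,0)$. There $J_+=m$ and $J_-=m(m-\mu)/(m+\mu-2)$, so that
\begin{equation}\label{E00}
E_n(0,0)=\frac{2m(\mu-1)}{m+\mu-2}\ne0.
\end{equation}

The zeros of $E_n$ give rise to normal modes.

\begin{lemma}\label{lem.mode}
If $E_n(\lambda,k)=0$, then there is a nonzero divergence-free mode field $u\in W^{1,2}_0$ such that $\cL u$ is a gradient and $\cT(u,u)=0$.
\end{lemma}

\begin{proof}
By \eqref{E00} we have $\kappa\ne0$. Choose $c\ne0$ annihilating \eqref{system}. Then $W^c$ is nonzero and decays exponentially. Let $\chi$ be the decaying solution of $\Delta\chi=\dv W^c$ with $\chi(1)=0$; it satisfies $\partial_r^j\chi=O(r^{-1-j})$. The field $u=W^c-\nabla\chi$ is divergence-free, and $u_\theta(1)=u_z(1)=0$. Also
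\[
-u_r(1)=\langle u,\nabla\phi\rangle=\langle W^c,\nabla\phi\rangle-\langle\nabla\chi,\nabla\phi\rangle=0.
\]
Lemma \ref{lem.diag} gives $\cL u=-\nabla L_\mu\chi$, whence $\cT(u,u)=0$. If $u=0$, then $\chi=rW^c_\theta/(in)$ decays exponentially and $L_\mu\chi=0$. The real part of $\langle L_\mu\chi,\chi\rangle=0$ then gives $\chi=0$, which contradicts $W^c\ne0$.
\end{proof}

The following proposition is proved in Appendices \ref{app.large} and \ref{app.small}.

\begin{proposition}\label{prop.E}
There are absolute constants $\alpha^*,\alpha_*>0$ such that $E_n$ has no zeros in $\{\Rea\lambda\ge0\}\times\R$ in each of the following cases:
\[
{\rm (1)}\ \ |\mu|^2=|n|\,|n+i\alpha|\ge\alpha^*;\qquad\qquad{\rm (2)}\ \ 0<|\alpha|\le\alpha_*.
\]
\end{proposition}

Thus every $\alpha$ in Theorem \ref{thm1} satisfies
\begin{equation}\tag{H}\label{H}
E_n(\lambda,k)\ne0\qquad\text{for all } n\in\Z\setminus\{0\},\ k\in\R,\ \Rea\lambda\ge0.
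\end{equation}
In the rest of this section and in Section \ref{sec.proof} we use only $\alpha\ne0$ and \eqref{H}.

\subsection{Estimate in a single mode}

For scalar functions and mode fields put
\[
\|y\|_X^2=\|y'\|^2+\|y/r\|^2+|\kappa|^2\|y\|^2.
\]
For bounded $n$, formula \eqref{gradnorm} gives $\|W\|_\lambda\le C\|W\|_X$.

\begin{proposition}\label{prop.mode}
Assume \eqref{H}. Let $1\le|n|\le M$, $0<|k|\le M$, and $|\lambda|\le\lambda_0$. Suppose that $u\in W^{1,2}_0$ is a divergence-free mode field such that $|\cT(u,w)|\le\cF\|w\|_\lambda$ for all divergence-free mode fields $w\in W^{1,2}_0$. Then $\|u\|_\lambda\le C\cF$, with $C$ independent of $n$, $k$, and $\lambda$.
\end{proposition}

\begin{proof}
(i) \emph{Passage to the impulse.} By the Hahn-Banach theorem, the restriction of $\cT(u,\cdot)$ to divergence-free fields extends to a functional $g$ on all mode fields in $W^{1,2}_0$, with $|g(w)|\le\cF\|w\|_\lambda$. The map $\dv:W^{1,2}_0\to L^2$ is onto. Indeed, as $k\ne0$, we can solve $\Delta\psi=f$ in $W^{2,2}$ and subtract from $\nabla\psi$ the lifting \eqref{lift} of its boundary value. Hence $\cL u+\nabla\pi=g$ for some $\pi\in L^2$.

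Since $\Rea\mu^2>0$ and $\Rea\kappa^2>0$, there is $\chi\in W^{2,2}\cap W^{1,2}_0$ with $L_\mu\chi=\pi$. The field $W=u+\nabla\chi\in W^{1,2}$ satisfies
\begin{equation}\label{Wproblem}
\cL W=g,\qquad W_\theta(1)=W_z(1)=0,\qquad\langle W,\nabla\phi\rangle=0.
\end{equation}

(ii) \emph{A particular solution.} We test $L_\mu W_z=g_z$ with $W_z$. The real part bounds $\|W_z'\|^2+\|W_z/r\|^2$ by $C\cF\|W_z\|_X$, and the full identity then bounds $|\kappa|^2\|W_z\|^2$ by the same quantity. Thus $\|W_z\|_X\le C\cF$. Since $\Rea(\mu\pm1)>0$, Lemma \ref{lem.scalar} provides solutions $W^0_\pm$ of $L_{\mu\pm1}W^0_\pm=g_\pm$. With $W^0_z=W_z$ we obtain a mode field $W^0$ such that
\[
\cL W^0=g,\qquad\|W^0\|_X+|W^0(1)|\le C\cF.
\]
By Lemma \ref{lem.diag}, $W=W^0+W^c$ for some $c=(c_+,c_-)$.

(iii) \emph{We claim that} $|\langle W^0,\nabla\phi\rangle|\le C\cF$. For $m\ge2$ this is clear, since $\|r\nabla\phi\|\le C$ by \eqref{hphi}.

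For $m=1$ that norm diverges logarithmically as $k\to0$, and we use the equation instead. Let $\varrho=\max\{2,|\kappa|^{-1}\}$. Let $\eta$ be the continuous piecewise linear function which vanishes at $r=1$ and for $r\ge2\varrho$, and equals $1$ on $[2,\varrho]$. Put
\[
e=(1,in,0),\qquad G=r^{-2}(-1,in,0).
\]
The last term of \eqref{gradnorm} vanishes for $\eta e$. Hence $\|\eta e\|_\lambda^2\le C(1+(k^2+|\lambda|)\varrho^2)\le C$. By \eqref{B} and $n^2=1$,
\[
\langle BW^0,\eta e\rangle=\int_1^\infty\eta\,\frac{inW^0_r-W^0_\theta}{r^2}\,r\dd r=-in\langle W^0,\eta G\rangle.
\]
Testing $\cL W^0=g$ with $\eta e$ therefore gives
\[
|\alpha|\,|\langle W^0,\eta G\rangle|\le(\cF+\|W^0\|_\lambda)\|\eta e\|_\lambda\le C\cF.
\]

It remains to compare $\nabla\phi$ with $\eta G$. Write
\begin{equation}\label{phi1}
\phi(r)=\frac{H(|k|r)}{rH(|k|)},\qquad H(t)=tK_1(t),\qquad H'(t)=-tK_0(t),\qquad H(0)=1.
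\end{equation}
Since $H'$ is bounded, $|\nabla\phi-\eta G|\le C|k|/r$ on $[2,\varrho]$. Elsewhere $|\nabla\phi-\eta G|\le Cr^{-2}$. Consequently
\[
|\langle W^0,\nabla\phi-\eta G\rangle|\le C(1+|k|\varrho)\|W^0/r\|+C\varrho^{-1}\|W^0\|\le C\|W^0\|_X,
\]
and the claim follows.

(iv) \emph{Conclusion.} By \eqref{Wproblem}, (ii), and (iii), both quantities in \eqref{system} are bounded by $C\cF$. The matrix of that system is continuous and invertible on the compact set $\{\Rea\lambda\ge0,\ |\lambda|\le\lambda_0,\ |k|\le M\}$. Hence $|c|\le C\cF$. Since \eqref{hphi} gives $\|h_\pm\|_X\le C$, we find $\|W\|_X\le C\cF$.

Finally, $u$ is orthogonal to $\nabla\chi$, so $\|u\|\le\|W\|$. Moreover, $\|\nabla u\|=\|\rot u\|=\|\rot W\|\le C\|\nabla W\|$. Thus $\|u\|_\lambda\le C\|W\|_\lambda\le C\cF$.
\end{proof}

\subsection{Resolvent estimate in the perturbed domain}

\begin{proposition}\label{prop.res}
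Assume \eqref{H}. There are $d_*\in(0,d_0]$ and $C_1\ge1$ such that, if $d\le d_*$, then
\begin{equation}\label{res}
\|v\|_\lambda\le C_1\|T_\lambda v\|_{\lambda,*}\qquad\text{for all } v\in\cV,\ \Rea\lambda\ge0,\ \lambda\ne0.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem.energy} (1) we may assume $|\lambda|\le\lambda_0$. Put $\cF=\|T_\lambda v\|_{\lambda,*}$. We split $v|_D=v^\flat+v^\natural+v^\sharp$ as follows:
\begin{itemize}
\item $v^\sharp$ consists of the modes with $|n|>M$ or $|k|>M$;
\item $v^\natural$ consists of the $r$- and $z$-components of the modes with $n=0$ and $|k|\le M$;
\item $v^\flat$ consists of the modes with $1\le|n|\le M$ and $|k|\le M$, together with the $\theta$-components of the modes with $n=0$ and $|k|\le M$.
\end{itemize}
Each part is divergence-free. The splitting is orthogonal both in $L^2(D)$ and for the Dirichlet form. By \eqref{B} we have $Bv^\natural=0$, and the only coupling between different parts is
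\begin{equation}\label{couple}
|\langle Bv^\flat,v^\natural\rangle|=2|\langle v^\flat_\theta/r,v^\natural_r/r\rangle|\le2\|\nabla v^\flat\|\|\nabla v^\natural\|,
\end{equation}
where we used \eqref{hardy} with $n=0$. This bound holds with any field of type $\flat$ in place of $v^\flat$.

Let $\ell$ be obtained by lifting the boundary value of $v^\flat$ in each mode. It is of type $\flat$, it vanishes for $r\ge2$, and by \eqref{poinc}
\begin{equation}\label{ell}
\|\ell\|_{W^{1,2}(D)}\le C\|v\|_{L^2(\partial D)}\le Cd^{\frac12}\|\nabla v\|.
\end{equation}
Then $u=v^\flat-\ell$ belongs to $\cV(D)$, and hence to $\cV$ after extension by zero.

If $w\in\cV(D)$ is of type $\flat$, then $\cT(u,w)=\cT(v,w)-\cT(\ell,w)$. So \eqref{rem} and \eqref{ell} give
\[
|\cT(u,w)|\le\big(\cF+Cd^{\frac12}\|\nabla v\|\big)\|w\|_\lambda.
\]
By the Plancherel theorem, the squared norm of the functional $\cT(u,\cdot)$ is the sum over $n$ and the integral over $k$ of its squared norms in the individual modes. We apply Proposition \ref{prop.mode} to the modes with $n\ne0$. In a mode with $n=0$ the field $u$ has only a $\theta$-component, so $\langle Bu,u\rangle=0$ and \eqref{coer} suffices. Altogether
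\begin{equation}\label{ubound}
\|u\|_\lambda\le C\cF+Cd^{\frac12}\|\nabla v\|.
\end{equation}

Now take $w=v-u\in\cV$. This field equals $\ell+v^\natural+v^\sharp$ in $D$ and equals $v$ in $\Omega\setminus D$. From \eqref{couple} and \eqref{ell} we get
\[
|\cT(u,w)|=|\cT(u,\ell)+\alpha\langle Bu,v^\natural\rangle|\le C\|u\|_\lambda\|\nabla v\|.
\]
Moreover,
\[
\langle Bw,w\rangle=\langle Bv^\sharp,v^\sharp\rangle+\langle B\ell,\ell+v^\natural\rangle+\langle Bv,v\rangle_{L^2(\Omega\setminus D)}.
\]
Lemma \ref{lem.energy} (2), \eqref{poinc}, \eqref{couple}, and \eqref{ell} then yield
\[
|\alpha\langle Bw,w\rangle|\le\tfrac14\|\nabla w\|^2+Cd^{\frac12}\|\nabla v\|^2.
\]
Since $\cT(w,w)=\cT(v,w)-\cT(u,w)$, we deduce from \eqref{coer} and \eqref{rem} that
\[
\big(2^{-\frac12}-\tfrac14\big)\|w\|_\lambda^2\le(\cF+Cd\|\nabla v\|)\|w\|_\lambda+C\|u\|_\lambda\|\nabla v\|+Cd^{\frac12}\|\nabla v\|^2.
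\]
Together with \eqref{ubound}, this gives $\|v\|_\lambda^2\le C\cF^2+C\cF\|v\|_\lambda+Cd^{\frac12}\|v\|_\lambda^2$. For small $d$ we obtain \eqref{res}.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec.proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Condition \eqref{H} holds by Proposition \ref{prop.E}, so we have \eqref{res}. Suppose that $T_\lambda$ is an isomorphism for some $\lambda\ne0$ with $\Rea\lambda\ge0$. By a Neumann series, so is $T_{\lambda'}$ whenever $|\lambda'-\lambda|\le|\lambda|/(2C_1)$, with a comparable bound. Starting from Lemma \ref{lem.energy} (1) and iterating, we find $\delta>0$ such that $T_\lambda$ is invertible and
\begin{equation}\label{sector}
\|T_\lambda^{-1}f\|_\lambda\le C\|f\|_{\lambda,*}\qquad\text{for }\lambda\ne0,\ |\arg\lambda|\le\tfrac\pi2+\delta.
\end{equation}
The Gagliardo-Nirenberg inequality gives $\|w\|_{L^p}\le C|\lambda|^{\frac32(\frac12-\frac1p)-\frac12}\|w\|_\lambda$ for $2\le p\le6$. We apply it to the solution and, by duality, to $f$. This yields
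\[
\|T_\lambda^{-1}f\|_{L^p}\le C|\lambda|^{\frac32(\frac1q-\frac1p)-1}\|f\|_{L^q},\qquad
\|\nabla T_\lambda^{-1}f\|\le C|\lambda|^{\frac32(\frac1q-\frac12)-\frac12}\|f\|_{L^q}.
\]
Insert these bounds into the Dunford integral
\begin{equation}\label{dunford}
e^{-t\A_V}f=\frac1{2\pi i}\int e^{t\lambda}\,T_\lambda^{-1}f\dd\lambda,
\end{equation}
taken along the boundary of $\{|\arg\lambda|<\frac\pi2+\delta,\ |\lambda|>t^{-1}\}$. We obtain \eqref{lplq} and \eqref{grad}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For $v_0\in\cV$ we have $T_\lambda(\lambda T_\lambda^{-1}v_0-v_0)=-\mathfrak a(v_0,\cdot)$ and $|\mathfrak a(v_0,w)|\le C\|v_0\|_{W^{1,2}}\|\nabla w\|$. Hence \eqref{sector} and \eqref{dunford} give $\|\nabla e^{-t\A_V}v_0\|\le C\|v_0\|_{W^{1,2}}$. With Theorem \ref{thm1} it follows that $\|e^{-t\A_V}v_0\|_{\mathcal X}\le C\|v_0\|_{W^{1,2}}$.

Let $\mathcal B(v,w)(t)=\int_0^te^{-(t-s)\A_V}(v\cdot\nabla w)(s)\dd s$. We use $\|v\cdot\nabla w\|_{L^{3/2}}\le C\|\nabla v\|\|\nabla w\|$ and Theorem \ref{thm1} with $q=\frac32$. For $j=0,1$ we find
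\begin{equation}\label{bil}
\begin{aligned}
\|\nabla^j\mathcal B(v,w)(t)\|&\le C\|v\|_{\mathcal X}\|w\|_{\mathcal X}\int_0^t\frac{(t-s)^{-\frac14-\frac j2}}{1+s}\dd s\\
&\le C\|v\|_{\mathcal X}\|w\|_{\mathcal X}\,\frac{\log(2+t)}{(1+t)^{\frac14+\frac j2}}.
\end{aligned}
\end{equation}
The contraction principle gives existence and the bound on $\|v\|_{\mathcal X}$ when $\varepsilon$ is small. The difference $w$ of two solutions satisfies $\|\nabla w(t)\|\le C\int_0^t(t-s)^{-\frac34}\|\nabla w(s)\|\dd s$, and therefore vanishes.

In view of \eqref{bil}, it remains to show that
\[
\|e^{-t\A_V}f\|+t^{\frac12}\|\nabla e^{-t\A_V}f\|\to0\qquad\text{for every } f\in L^2_\sigma(\Omega).
\]
If $|\langle f,w\rangle|\le C_f\|\nabla w\|$ on $\cV$, this expression is $O(t^{-\frac12})$ by \eqref{sector} and \eqref{dunford}. Such $f$ are dense in $L^2_\sigma(\Omega)$, because they include the range of the Stokes operator, which is self-adjoint and injective. Theorem \ref{thm1} with $p=q=2$ completes the proof.
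\end{proof}

\appendix

\section{Estimates of the modified Bessel functions}\label{app.bessel}

Fix $\nu$ with $\Rea\nu>0$, and let $|\arg t|\le\frac\pi4$. The expansions at $0$ and at $\infty$ in \cite[Sections 9.6 and 9.7]{AS} give $t^\nu K_\nu(t)\to2^{\nu-1}\Gamma(\nu)$ as $t\to0$, and
\begin{equation}\label{Kbound}
|K_\nu(t)|+|tK_\nu'(t)|\le C|t|^{-\Rea\nu}e^{-|t|/2}.
\end{equation}
They also give $|I_\nu(t)|\le C|t|^{\Rea\nu}$ for $|t|\le1$, and $|I_\nu(t)|\le Ce^{\Rea t}$, $|K_\nu(t)|\le Ce^{-\Rea t}$ for $|t|\ge1$. Distinguishing the positions of $|\kappa|r$ and $|\kappa|\rho$ relative to $1$, we deduce
\begin{equation}\label{kernel}
|I_\nu(\kappa r)K_\nu(\kappa\rho)|\le C\,(r/\rho)^{\min\{\Rea\nu,\frac12\}},\qquad0<r\le\rho.
\end{equation}

\begin{lemma}\label{lem.scalar}
Let $\Rea\nu>0$, $\kappa\ne0$, and $|\arg\kappa|\le\frac\pi4$. Let $g$ be a functional on $W^{1,2}_0$ with $|g(w)|\le\cF\|w\|_X$. Then $L_\nu y=g$ has a solution in $r>1$ with $\|y\|_X+|y(1)|\le C\cF$, where $C$ depends only on $\nu$.
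\end{lemma}

\begin{proof}
The real part of $e^{-i\arg\kappa}\langle L_1w,w\rangle$ is at least $2^{-\frac12}\|w\|_X^2$. So there is $y_1\in W^{1,2}_0$ with $L_1y_1=g$ and $\|y_1\|_X\le C\cF$. Extend $y_1$ by zero to $r<1$, and for $r>0$ put
\[
y_2(r)=(1-\nu^2)\int_1^\infty I_\nu(\kappa\min\{r,\rho\})\,K_\nu(\kappa\max\{r,\rho\})\,y_1(\rho)\,\frac{{\rm d}\rho}{\rho}.
\]
Then $L_\nu y_2=(1-\nu^2)r^{-2}y_1$, so $y=y_1+y_2$ solves $L_\nu y=g$ in $r>1$.

In the variable $s=\log r\in\R$, the bound \eqref{kernel} and Young's inequality give $\|y_2\|_{L^2({\rm d}s)}\le C\cF$. Therefore $-\partial_s^2y_2+\kappa^2e^{2s}y_2$ is bounded by $C\cF$ in $L^2({\rm d}s)$. Multiply it by $e^{-i\arg\kappa}\eta^2\overline{y_2}$, where $\eta$ is a cut-off with $|\partial_s\eta|\le1$, take the real part, and let $\eta\to1$. This gives $\|y_2\|_X\le C\cF$. Finally, $|y(1)|^2\le\int_0^\infty(|\partial_sy|^2+|y|^2)\dd s\le\|y\|_X^2$.
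\end{proof}

\section{Proof of Proposition \ref{prop.E} (1)}\label{app.large}

In this appendix all constants are absolute. We use the following known property of the Airy function.

\begin{lemma}[{\cite{Ro}; see also \cite[Section 8]{CLWZ}}]\label{lem.airy}
The function $A_0(\xi)=\int_{e^{i\pi/6}\xi}^{\infty}{\rm Ai}(t)\dd t$ has no zeros in the half-plane $\Ima\xi\le0$, and $\Rea(A_0'/A_0)<0$ there.
\end{lemma}

By \eqref{E00} we may assume $\kappa\ne0$. In the variable $s=\log r\ge0$, the function $P(s)=h_\pm(e^s)$ solves
\begin{equation}\label{Peq}
P''=(Q+1\pm2\mu)P,\qquad Q(s)=\mu^2+\kappa^2e^{2s}.
\end{equation}
We introduce the local scale
\[
N(s)=\max\big\{|Q(s)|^{\frac12},\ |\kappa e^s|^{\frac23}\big\},\qquad N=N(0).
\]
Since $|\mu|^2\le N(s)^2+N(s)^3$, for $|\mu|\ge2$ we have
\begin{equation}\label{Nlow}
N(s)\ge c|\mu|^{\frac23}.
\end{equation}
Either $N=|\kappa|^{\frac23}\le N(s)$, or $N^2=|Q(0)|\le N(s)^2+2sN(s)^3$. In both cases
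\begin{equation}\label{Nvar}
N\le C(1+Ns)^{\frac13}N(s).
\end{equation}

Fix $s_0\ge0$, write $N_0=N(s_0)$, and set $s=s_0+t/N_0$. By \eqref{Nlow}, the coefficient in \eqref{Peq} becomes, in the variable $t$,
\[
a_0+a_1\tfrac{N_0}2\big(e^{2t/N_0}-1\big)+O(|\mu|^{-\frac13}),\qquad
a_0=\frac{Q(s_0)}{N_0^2},\quad a_1=\frac{2\kappa^2e^{2s_0}}{N_0^3}.
\]
Here $\max\{|a_0|,\frac12|a_1|\}=1$ and $\Rea a_0\ge0$. Also $0\le\Rea a_1\le2/N_0$, because $0\le\Rea\kappa^2e^{2s_0}\le\Rea Q(s_0)$. Hence, along any sequence of parameters with $|\mu|\to\infty$, a subsequence of the rescaled equations converges locally uniformly to an equation
\begin{equation}\label{limit}
P''=(a_0+a_1t)P,\qquad\Rea a_0\ge0,\quad a_1\in i\R,\quad(a_0,a_1)\ne(0,0).
\end{equation}

\begin{lemma}\label{lem.decay}
If $|\mu|$ is large enough, then $h_\pm(1)\ne0$, and $P_\pm(s)=h_\pm(e^s)/h_\pm(1)$ satisfies
\[
|P_\pm'(0)|\le CN,\qquad e^s|P_\pm(s)|\le C\exp\big(-c(Ns)^{\frac23}\big),\quad s\ge0.
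\]
\end{lemma}

\begin{proof}
For a solution $P$ of \eqref{Peq} put $\cH=-\Rea(P'\overline P)$. Then $-\cH'=|P'|^2+\Rea(Q+1\pm2\mu)|P|^2$. We claim that there is $c_0\in(0,\frac14)$ such that, for large $|\mu|$, every solution satisfies
\begin{equation}\label{local}
\cH(s_0)-\cH(s_0+N_0^{-1})\ge c_0\max_{[s_0,\,s_0+N_0^{-1}]}\big(N_0^{-1}|P'|^2+N_0|P|^2\big)
\end{equation}
for every $s_0\ge0$. Suppose not. Rescale a sequence of counterexamples as above, and normalize it so that $\max_{[0,1]}(|\partial_tP|^2+|P|^2)=1$. A subsequence converges in $C^1([0,1])$ to a nonzero solution of \eqref{limit} with
\[
\int_0^1\big(|P'|^2+\Rea a_0\,|P|^2\big)\dd t\le0.
\]
This solution is a nonzero constant, which is impossible because $(a_0,a_1)\ne(0,0)$. The claim follows.

Now let $P(s)=h_\pm(e^s)$, and define $s_0=0$ and $s_{j+1}=s_j+N(s_j)^{-1}$. Then $s_j\to\infty$ and $\cH(s_j)\to0$. By \eqref{local} the sequence $\cH(s_j)$ decreases, so it is nonnegative. The right-hand side of \eqref{local} is at least $2c_0\cH(s_0)$, and therefore
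\[
\cH(s_j)\le(1-2c_0)^j\,\cH(0).
\]
At $s=0$ we also have $c_0N^{-1}|P'(0)|^2\le\cH(0)\le|P'(0)||P(0)|$. Thus $|P'(0)|\le c_0^{-1}N|P(0)|$, and in particular $P(0)\ne0$. Normalizing $P(0)=1$ and using \eqref{local} again, we obtain
\begin{equation}\label{geom}
|P(s)|^2\le C\,\frac{N}{N(s_j)}\,(1-2c_0)^j,\qquad s_j\le s\le s_{j+1}.
\end{equation}

By \eqref{Nvar}, the numbers $t_j=Ns_j$ satisfy $t_{j+1}\le t_j+C(1+t_j)^{\frac13}$. Hence $(1+t_j)^{\frac23}\le C(1+j)$ and $N/N(s_j)\le C(1+j)^{\frac12}$. Moreover, $s_{j+1}\le C(1+j)|\mu|^{-\frac23}$ by \eqref{Nlow}. For large $|\mu|$, the bound \eqref{geom} thus gives $e^s|P(s)|\le Ce^{-cj}$ on $[s_j,s_{j+1}]$. On this interval $(Ns)^{\frac23}\le C(1+j)$, and the lemma follows.
\end{proof}

Next we describe the harmonic weight. Put
\[
\varphi(s)=\phi(e^s),\qquad\beta(s)=(n^2+k^2e^{2s})^{\frac12},\qquad\sigma=-\varphi'/\varphi>0.
\]
Then $\varphi''=\beta^2\varphi$, $\sigma'=\sigma^2-\beta^2$, and $0\le\beta'\le\beta$. If $\sigma<\beta$ at some point, then $\sigma$ later becomes negative. If $\sigma>\beta+1$ at some point, then $(\sigma-\beta)'\ge(\sigma-\beta)^2$ from there on, and $\sigma$ blows up. Hence $\beta\le\sigma\le\beta+1$. The function $\omega(s)=\varphi'(s)/\varphi'(0)$ has $-\omega'/\omega=\beta^2/\sigma$, and so
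\begin{equation}\label{weight}
0<\omega\le1,\qquad\beta-1\le-\omega'/\omega\le\beta.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop.E} (1)]
Suppose that $E_n(\lambda,k)=0$ along a sequence of parameters $(\alpha,n,k,\lambda)$ with $|\mu|\to\infty$. Dividing \eqref{E} by $\mu\sigma(0)h_+(1)h_-(1)$, we get
\begin{equation}\label{zero}
\int_0^\infty e^s\Big(\omega\,(P_++P_-)+\frac{n^2\varphi}{\mu\sigma(0)}\,(P_+-P_-)\Big)\dd s=0.
\end{equation}
The coefficient of $P_+-P_-$ has modulus at most $1$, since $|\mu|\ge m$ and $\sigma(0)\ge m$.

We pass to a subsequence for which the equations rescaled at $s_0=0$ converge to \eqref{limit}. As $\beta(0)^2\le\Rea Q(0)\le N^2$, we may also assume $\beta(0)/N\to b\in[0,1]$. Then \eqref{weight} gives $\omega(t/N)\to e^{-bt}$. By Lemma \ref{lem.decay}, both $P_+(t/N)$ and $P_-(t/N)$ converge to the unique decaying solution $P_\infty$ of \eqref{limit} with $P_\infty(0)=1$. The same lemma provides an integrable majorant. Substituting $s=t/N$ in \eqref{zero}, we arrive at
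\begin{equation}\label{zerolim}
\int_0^\infty e^{-bt}P_\infty(t)\dd t=0.
\end{equation}

If $a_1=0$, then $P_\infty=e^{-\sqrt{a_0}\,t}$ and \eqref{zerolim} is false. Otherwise, after taking complex conjugates if necessary, $a_1=i\tau^3$ with $\tau>0$. Then $P_\infty(t)$ is a multiple of $A_0'(\xi+\tau t)$, where $\xi=-ia_0\tau^{-2}$ satisfies $\Ima\xi\le0$. We now argue as in \cite{Ro}. Integration by parts turns \eqref{zerolim} into
\[
A_0(\xi)=b\int_0^\infty e^{-bt}A_0(\xi+\tau t)\dd t.
\]
By Lemma \ref{lem.airy} we have $A_0(\xi)\ne0$ and $|A_0(\xi+\tau t)|<|A_0(\xi)|$ for $t>0$. This is a contradiction.
\end{proof}

\section{Proof of Proposition \ref{prop.E} (2)}\label{app.small}

The issue here is the near resonance at exponentially small $\lambda$, which was analyzed for planar flows in \cite{Ma,H1}. We compare phases as in those papers, and check that the axial wave number shifts the phase too little to produce a zero.

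Suppose that $E_n(\lambda,k)=0$ along a sequence with $0\ne\alpha\to0$. For the field $u$ of Lemma \ref{lem.mode}, the bounds \eqref{coer} and \eqref{Bu} give
\[
2^{-\frac12}\|u\|_\lambda^2\le|\alpha|\big(\|\nabla u\|\|u/r\|+\|u/r\|^2\big).
\]
If $m\ge2$, then $\|u/r\|\le\|\nabla u\|$ by \eqref{hardy}, which is absurd for small $\alpha$. So we may assume $m=1$. Since $\|u/r\|\le|\kappa|^{-1}\|u\|_\lambda$, we must have $\kappa\to0$, and hence $k\to0$.

Put $\zeta=\mu-1=in\alpha/(\mu+1)$, so that $\zeta\to0$ and $\Rea\zeta>0$. By \eqref{phi1},
\[
\vartheta:=-r\phi'-\phi=\frac{k^2rK_0(|k|r)}{H(|k|)},
\]
with $\vartheta=0$ when $k=0$. The equation $E_n=0$ reads
\begin{equation}\label{small}
K_\zeta(\kappa)\frac{J_+}{h_+(1)}+\zeta\int_1^\infty\phi\,K_\zeta(\kappa r)\dd r+c=0,\qquad
c=\mu\int_1^\infty\vartheta\,K_\zeta(\kappa r)\dd r.
\end{equation}

Set $\Gamma_\pm(t)=\Gamma(1\pm\zeta)(t/2)^{\mp\zeta}$. The power series of $K_\zeta$ gives, uniformly for small $\zeta$ and $|\arg t|\le\frac\pi4$,
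\[
K_\zeta(t)=\frac{\Gamma_+(t)-\Gamma_-(t)}{2\zeta}+O(|t|),\qquad|t|\le1.
\]
The formula $K_\zeta(t)=\int_0^\infty e^{-t\cosh x}\cosh(\zeta x)\dd x$ gives
\[
|K_\zeta(t)|\le K_{\Rea\zeta}(\Rea t)\le C|t|^{-\frac14}e^{-|t|/2}.
\]
We treat the three terms of \eqref{small} in turn.

(i) The functions $r^{\mu+1}h_+$, $r\phi$, and $-r^2\phi'$ are bounded and equal to $1+O(|\kappa|r)$. Since $(1+\mu)\int_1^\infty r^{-\mu-2}\dd r=1$, we have $J_+/h_+(1)=1+O(|\kappa|)$. The first term is thus $(\Gamma_+(\kappa)-\Gamma_-(\kappa))/(2\zeta)+o(1)$.

(ii) In the second term, the range $r\ge|\kappa|^{-1}$ contributes $O(|\zeta|)$. On the remaining range we replace $\phi$ by $r^{-1}$ and $K_\zeta$ by its principal part, again with error $O(|\zeta|)$. We integrate using $t\Gamma_\pm'=\mp\zeta\Gamma_\pm$, and note that $\Gamma_++\Gamma_-=2+O(|\zeta|^2)$ when $|t|=1$. The result is $(\Gamma_+(\kappa)+\Gamma_-(\kappa)-2)/(2\zeta)+o(1)$.

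(iii) Since $\Rea\kappa\ge|k|$ and $\int_0^\infty tK_0(t)^2\dd t=\frac12$,
\[
|c|\le\frac{|\mu|}{H(|k|)}\int_0^\infty tK_0(t)K_{\Rea\zeta}(t)\dd t=\frac12+o(1).
\]

Thus \eqref{small} becomes $\Gamma_+(\kappa)=1-\zeta(c+o(1))$. Taking logarithms, we find an integer $j$ with
\[
\log\frac2\kappa+\Gamma'(1)+c+o(1)=\frac{2\pi ij}{\zeta}.
\]
The left-hand side is unbounded, so $j\ne0$. Its imaginary part has modulus at most $\frac\pi4+\frac12+o(1)$. On the other hand,
\[
\Rea\frac1\zeta=\frac{\Ima\mu}{n\alpha}=\frac1{2\Rea\mu}\to\frac12,
\]
so the imaginary part of the right-hand side has modulus at least $\pi-o(1)$. This contradiction completes the proof.\qed

\end{document}
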